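\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{exm}[subsection]{Example}
\newtheorem{tit}[subsection]{}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cV{\mathcal{V}}
\def\PP{\mathcal{P}}
\def\II{\mathbb{I}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\Sg{\Sigma}
\def\Ch{\mathrm{Ch}}
\def\Ver{\mathrm{Ver}}
\def\St{\mathrm{St}}
\def\Sym{\mathrm{Sym}}
\def\Ind{\mathrm{Ind}}
\def\Pro{\mathrm{Pro}}
\def\Rep{\mathrm{Rep}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Map{\mathrm{Map}}
\def\CAlg{\mathrm{CAlg}}
\def\cdga{\mathrm{cdga}}
\def\Com{\mathcal{C}om}

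\begin{document}
\title{Operads and commutative cochains\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}Over a completion of the Verlinde category $\Ver_{p^\infty}$, every operad is admissible and every $E_\infty$-algebra is equivalent to a strictly commutative one. Sullivan's polynomial forms satisfy the Poincar\'e lemma there, and they embed the $p$-adic homotopy theory of nilpotent spaces of finite type fully faithfully in that of commutative dg algebras. We give a necessary and sufficient condition for a tensor category to allow such a rectification.\end{abstract}

\section*{Introduction}

In characteristic zero, homotopical algebra can be done with strict algebras. The algebras over any dg operad form a model category, and weakly equivalent operads have equivalent homotopy theories of algebras, cf. Hinich \cite{H}. Moreover, the cochains of a space have a commutative model, the algebra of polynomial forms, which encodes the rational homotopy type, cf. Sullivan \cite{S}, Bousfield-Gugenheim \cite{BG}. All three statements fail for complexes of vector spaces in characteristic $p$. The axiomatic theory of Berger and Moerdijk \cite{BM} traces the difficulty to the interval. A cocommutative interval would make all operads admissible, but there is none, and their theorems on chain operads are accordingly restricted to reduced resp. $\Sg$-cofibrant operads. Likewise, the Steenrod operations exclude commutative cochains, and Mandell's $p$-adic analogue \cite{Man} of Sullivan's theorem is a theorem about $E_\infty$-algebras.

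We show that all three statements become true in characteristic $p$ after an extension of scalars. What has to be extended is the tensor category of vector spaces. The extension we use is the Verlinde category $\Ver_{p^\infty}=\bigcup_n\Ver_{p^n}$ of Benson-Etingof-Ostrik \cite{BEO} and Coulembier \cite{C}. This rigid abelian symmetric monoidal category was found for an unrelated reason: it is conjectured to take the place of super vector spaces in Deligne's theorem on fibre functors. We complete it so that it has enough projectives, and call the result $\cV$. For complexes in $\cV$, with quasi-isomorphisms as weak equivalences and epimorphisms as fibrations, we prove the following.

\emph{Every operad is admissible, every weak equivalence of operads induces a Quillen equivalence, and commutative dg algebras have the same homotopy theory as $E_\infty$-algebras} (Theorem \ref{main}). \emph{Sullivan's formula defines a strictly commutative model $A(X)$ for the cochains of a space $X$, and the functor $A$ is homotopically fully faithful on connected $p$-complete nilpotent spaces of finite $p$-type} (Theorem \ref{padic}).

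We also determine when such a rectification is possible. For a category with exact tensor product and enough projectives, the only obstruction is the $E_\infty$-algebra of cochains on the circle: once this one algebra has a commutative model, algebras over all operads can be rectified (Theorems \ref{criterion} and \ref{rectify}). An equivalent condition is that $\Sg_r$ act freely, in the homological sense, on the $r$-th tensor power of each projective object. In $\Ver_{p^n}$ this freeness holds exactly for $r<p^n$ (Theorem \ref{threshold}). Consequently, no tensor category which maps to a finite stage $\Ver_{p^n}$ could be used instead of $\Ver_{p^\infty}$.

Strictly commutative models of another kind are known. Richter-Shipley \cite{RSh} and Richter-Sagave \cite{RSa} represent $E_\infty$-algebras resp. cochains, over any ring, by commutative monoids in diagrams of complexes indexed by finite sets and injections. Pavlov-Scholbach \cite{PS2} prove admissibility and rectification for all operads in symmetric spectra. These constructions use a convolution product and a localized class of weak equivalences, whereas here the tensor product is exact and nothing is localized. Karoubi \cite{K} keeps ordinary complexes and weakens commutativity instead. The general mechanism by which flat tensor powers lead to rectification is well understood, cf. \cite{PS}. The new points are that the mechanism is at work in $\Ver_{p^\infty}$, that the circle detects it, and that no information about $p$-adic spaces is lost. The last point is not a formal consequence of Mandell's theorem, because the unit has higher self-extensions in the Verlinde categories \cite{BE}. We make no claim of full faithfulness for $E_\infty$-algebras other than cochains.\vspace{2ex}

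The article is organized as follows.\vspace{1ex}

Section $1$ describes the categories in which we work and the completion of a tensor category.

Section $2$ constructs polynomial forms and proves the criterion for admissibility.

Section $3$ deduces the two comparison theorems, for weak equivalences of operads and for $E_\infty$-algebras.

Section $4$ applies the criterion to the Verlinde categories.

Section $5$ proves the $p$-adic version of Sullivan's theorem.

The Appendix proves the two results on $\Ver_{p^n}$ on which Sections $4$ and $5$ rest. Both come from the representation theory of $SL_2$.

\section{Tensor categories and their completions}

Throughout, $k$ is a field. Complexes are unbounded and cohomologically graded. A \emph{cdga} is a commutative monoid in complexes. Operads are symmetric, may have any set of colours, and are not assumed to be reduced.

\begin{tit}\emph{Bases.}\label{base}\end{tit}

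A \emph{base} is a $k$-linear Grothendieck abelian category $\cA$ with a $k$-bilinear closed symmetric monoidal structure $(\otimes,I)$ such that
\begin{itemize}\item the tensor product is exact in each variable;
\item $\cA$ is generated by a set of compact projective objects which is closed under $\otimes$.\end{itemize}
The unit $I$ need not be projective. The first condition gives the K\"unneth formula $H(X\otimes Y)=H(X)\otimes H(Y)$. The second implies that products are exact, and that $\Ch(\cA)$ has a cofibrantly generated model structure with quasi-isomorphisms as weak equivalences and epimorphisms as fibrations, cf. \cite{CH}. A generating cofibration attaches a cell $Q[-n]$, with $Q$ one of the projective generators. As in \cite{BM}, an operad in $\Ch(\cA)$ is \emph{admissible} if its algebras form a model category whose weak equivalences and fibrations are the underlying ones.

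Inverting the quasi-isomorphisms gives a presentably symmetric monoidal $\infty$-category $\cD(\cA)$. We write $\CAlg(\cD(\cA))$ for the $\infty$-category of its $E_\infty$-algebras. Every cdga defines such an algebra. For a space $X$, the $E_\infty$-algebra of \emph{cochains} $I^X$ is the limit of the constant diagram $I$ over $X$. When $\cA$ is the category of vector spaces, this is the usual cochain algebra $k^X$. If each $H_i(X;k)$ is finite dimensional, exactness of products gives $I^X\simeq k^X\otimes_kI$.

\begin{tit}\emph{Flat actions.}\label{flat}\end{tit}

Let a finite group $\Gamma$ act on an object $N$ of a $k$-linear abelian category. The objects $H_i(\Gamma;N)$ and $H^i(\Gamma;N)$ are defined by the bar resolution. We call $N$ \emph{$\Gamma$-flat} if the functor $M\mapsto(M\otimes_kN)_\Gamma$ is exact on finite dimensional $k\Gamma$-modules. Exact $k$-linear functors preserve flatness, and they reflect it if they are faithful. A vector space is $\Gamma$-flat iff it is a projective $k\Gamma$-module.

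In a symmetric monoidal category of this kind, an object $P$ is called \emph{$\Sg$-flat} if $P^{\otimes r}$ is $\Sg_r$-flat for all $r$. In characteristic zero every object is $\Sg$-flat. In characteristic $p$ no non-zero vector space is.

\begin{tit}\emph{Completions.}\label{completion}\end{tit}

A \emph{tensor category} is an essentially small $k$-linear rigid abelian symmetric monoidal category $\cC$, with objects of finite length and $\End(I)=k$. In such a category, tensoring with a non-zero object is exact and faithful, cf. \cite[ch. 4]{EGNO}. A \emph{tensor functor} is an exact $k$-linear strong symmetric monoidal functor.

Choose an infinite cardinal $\kappa$ which bounds the number of morphisms in a skeleton of $\cC$; our results hold for any such choice. Let $\Pro\,\cC$ be the category of pro-objects indexed by sets of cardinality at most $\kappa$. The \emph{completion} of $\cC$ is
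$$\widehat{\cC}=\Ind(\Pro\,\cC).$$
This imitates the way in which the solid $\FF_p$-vector spaces of Clausen and Scholze arise from finite ones.

\begin{lma}\label{hat}The completion $\widehat{\cC}$ is a base. Projective objects of $\cC$ remain projective in $\widehat{\cC}$, and $\Ext^*_{\widehat{\cC}}(I,I)=\Ext^*_\cC(I,I)$.\end{lma}

\begin{proof}Call an object of $\Ind\,\cC$ small if it is a union of at most $\kappa$ subobjects of finite length. Small objects are closed under subobjects, quotients, finite sums and tensor products, and duality identifies them with the opposite of $\Pro\,\cC$. Hence $\Pro\,\cC$ is abelian with exact tensor product.

By Baer's criterion, an object $J$ of $\Ind\,\cC$ is injective as soon as $\Hom(-,J)$ is exact on $\cC$. Thus the injectives of $\Ind\,\cC$ include those of $\cC$. They are closed under filtered colimits and hence, by rigidity, under tensoring with any object. The small object argument for the monomorphisms of $\cC$ embeds every small object in a small injective. Dually, $\Pro\,\cC$ has enough projectives, and these are closed under $\otimes$. They are compact projective generators of $\widehat{\cC}$. The tensor product of $\widehat{\cC}$ is exact, since short exact sequences in $\widehat{\cC}$ are filtered colimits of short exact sequences in $\Pro\,\cC$.

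Finally, a projective resolution of $I$ in $\Pro\,\cC$ is dual to an injective resolution of $I$ in $\Ind\,\cC$. The latter computes $\Ext^*_\cC(I,I)$ by \cite[thm. 15.3.1]{KS}.\end{proof}

\section{Polynomial forms and admissibility}

In this section, $\cA$ is an arbitrary base. A \emph{commutative interval} is a cdga $J$ whose unit $I\to J$ is a quasi-isomorphism, together with a map of cdgas $J\to I\times I$ which is an epimorphism of complexes. This is the cochain version of the cocommutative interval of \cite[prp. 4.1]{BM}.

\begin{tit}\emph{Polynomial forms.}\label{forms}\end{tit}

Let $\epsilon:P\to I$ be an epimorphism. Write $DP$ for the complex $P\overset{id}{\to}P$ in degrees $0,1$. The map $\epsilon$ defines a chain map $DP\to I$. Using the diagonal $DP\to(DP)^{\oplus(n+1)}$, we put
$$\Omega_n=\Sym\big((DP)^{\oplus(n+1)}\big)\otimes_{\Sym(DP)}I.$$
If the $n+1$ copies of $P$ are named $t_0,\dots,t_n$, this is Sullivan's formula
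$$\Omega_n=\Sym(t_0,\dots,t_n,dt_0,\dots,dt_n)\big/\big(\textstyle\sum t_i-\epsilon,\ \sum dt_i\big).$$
The usual faces and degeneracies make $\Omega_\bullet$ a simplicial cdga with $\Omega_0=I$. The cdga of \emph{polynomial forms} on a simplicial set $X$ is $A(X)=\lim_{\Delta[n]\to X}\Omega_n$.

\begin{lma}\label{poincare}The restriction $\Omega_n\to A(\partial\Delta[n])$ is an epimorphism. If $P$ is $\Sg$-flat, then $I\to\Omega_n$ is a quasi-isomorphism.\end{lma}

\begin{proof}For the first assertion, we must show that each simplicial object $\Omega^q_\bullet$ has vanishing homology. Indeed, after applying $\Hom(Q,-)$ with $Q$ projective, the assertion is that a certain simplicial abelian group is a contractible Kan complex. By the shuffle map, $H_*(\Omega^q_\bullet)$ is a unital module over the algebra $H_0(\Omega^0_\bullet)$. This algebra is zero, since the two faces of $t_1:P\to\Omega^0_1$ are $0$ and the epimorphism $\epsilon$.

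For the second assertion, eliminate $t_0$. This gives $\Omega_n\cong\Sym(W\otimes_kP)$, where $W$ is an acyclic complex of vector spaces of dimension $2n$. For $r>0$, the complex $\Sym^r(W\otimes_kP)=(W^{\otimes r}\otimes_kP^{\otimes r})_{\Sg_r}$ is acyclic by flatness.\end{proof}

\begin{thm}\label{criterion}For a base $\cA$, the following conditions are equivalent:\vspace{1ex}

(a) the unit is a quotient of a $\Sg$-flat object;

(b) there is a commutative interval;

(c) the $E_\infty$-algebra $I^{S^1}$ is equivalent to a cdga;

(d) $H_i(\Sg_r;M\otimes Q^{\otimes r})=0$ for all $i>0$, all $r$, all projective $Q$ and all objects $M$ of $\cA$ with $\Sg_r$-action;

(e) the operad $\Com$ is admissible;

(f) every operad in $\Ch(\cA)$ is admissible.\end{thm}

A base satisfying these conditions will be called a \emph{de Rham base}. Condition (d) is a form of the symmetric flatness of \cite{PS}. By taking homology one factor at a time, it implies
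\begin{equation}\label{young}H_i(\Sg_{m_1}\times\cdots\times\Sg_{m_l};\,M\otimes Q_1^{\otimes m_1}\otimes\cdots\otimes Q_l^{\otimes m_l})=0\qquad(i>0)\end{equation}
for projective $Q_j$ and any $M$ with an action of the product. This only uses (d) in the arities $m_1,\dots,m_l$.

\begin{proof}(a)$\Rightarrow$(b). Take $J=\Omega_1$ and use (\ref{poincare}).

(b)$\Rightarrow$(f). If $B$ is an algebra over an operad, then so is $B\otimes J$, because $J$ is commutative. By the K\"unneth formula, $B\to B\otimes J\to B\times B$ is a functorial path-object. All algebras are fibrant and the forgetful functor preserves filtered colimits. Hence Quillen's path-object argument applies, cf. \cite[2.5, 2.6]{BM}.

(f)$\Rightarrow$(e)$\Rightarrow$(b). The first implication is trivial. For the second, factor the diagonal $I\to I\times I$ as a weak equivalence followed by a fibration.

(b)$\Rightarrow$(c). The fibre product $J\times_{I\times I}I$ is a homotopy pullback, and $J\simeq I$. It therefore represents $I^{S^1}$.

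(d)$\Rightarrow$(a). By (d), every projective object is $\Sg$-flat.

(c)$\Rightarrow$(d). Let $B$ be a cdga equivalent to $I^{S^1}$. We argue by induction on $r$, the cases $r\leq1$ being trivial. Let $r\geq2$ and put $N=M\otimes Q^{\otimes r}$. The reduced cochains of $S^1$ give a split monomorphism $x:I[-1]\to B$ in $\cD(\cA)$. Consider the $\Sg_r$-equivariant map
$$\theta:N\otimes(I[-1])^{\otimes r}\xrightarrow{\ 1\otimes x^{\otimes r}\ }N\otimes B^{\otimes r}\longrightarrow N\otimes B,$$
where the second arrow is the multiplication and $\Sg_r$ acts trivially on $B$. We compute the effect of $\theta$ on homotopy orbits in two ways.

First, multiplication of cochains is induced by the diagonal. Thus $\theta=1\otimes x\delta^*$, where $\delta:S^1\to(S^1)^{\wedge r}=S^r$ is the reduced diagonal. The faces of the arrangement of hyperplanes $u_i=u_j$ in $\mathbb{R}^r$ make $S^r/S^1$ a finite pointed $\Sg_r$-complex, whose isotropy groups away from the base point are \emph{proper} Young subgroups. So the fibre of $\delta^*$ is a finite complex of permutation modules with these stabilizers. By the induction hypothesis and (\ref{young}), $N$ has no higher homology over any proper Young subgroup. It follows that $\theta_{h\Sg_r}$ is injective on cohomology in all degrees below a bound which does not depend on $M$.

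Secondly, let $Z^i$ denote the cocycles of $B$ in degree $i$. Since $Q$ is projective, the epimorphism $Q\otimes Z^1\to Q\otimes H^1(B)=Q$ has a section $s$. For the same reason, the chain map $s:Q[-1]\to Q\otimes B$ represents $1\otimes x$. Therefore $\theta$ is represented by $1_M\otimes s^{\otimes r}$ followed by the multiplication. As $B$ is \emph{strictly} commutative, this equivariant chain map factors through
$$N\otimes Z^r[-r]\to N\otimes B,$$
with trivial action on $Z^r$ and $B$. On homotopy orbits, the latter map becomes $N_{h\Sg_r}\otimes Z^r[-r]\to N_{h\Sg_r}\otimes B$. It is zero on cohomology by the K\"unneth formula, because $H^r(B)=0$.

The domain of $\theta$ is $N[-r]$ twisted by the sign character, which can be absorbed in $M$. We conclude that there is an $i_0$ with $H_i(\Sg_r;M\otimes Q^{\otimes r})=0$ for all $i\geq i_0$ and all $M$. Now let $M'$ be the cokernel of the embedding $M\to k\Sg_r\otimes_kM$. Then $H_i(\Sg_r;M\otimes Q^{\otimes r})\cong H_{i+1}(\Sg_r;M'\otimes Q^{\otimes r})$ for $i>0$, and descending induction on $i$ proves (d).\end{proof}

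\begin{cor}\label{operads}Over a de Rham base, the category of all operads with a given set of colours is a model category, with weak equivalences and fibrations defined aritywise.\end{cor}

\begin{proof}These operads are the algebras over a coloured operad \cite{BM2}.\end{proof}

\section{Comparison theorems}

In this section, $\cA$ is a de Rham base. The first theorem has the form of \cite[thm. 4.4]{BM}, with all hypotheses on the operads removed.

\begin{thm}\label{rectify}Let $\phi:O\to O'$ be an aritywise quasi-isomorphism of operads in $\Ch(\cA)$ with the same colours. Then $(\phi_!,\phi^*)$ is a Quillen equivalence between $O$-algebras and $O'$-algebras.\end{thm}

\begin{proof}The functor $\phi^*$ preserves fibrations, and it preserves and reflects weak equivalences. So we only need to see that $B\to\phi^*\phi_!B$ is a quasi-isomorphism for a cellular $O$-algebra $B$.

As a graded algebra, $B$ is free on a well-ordered family of cells $V_\alpha=Q_\alpha[-n_\alpha]$, and the differential of $V_\alpha$ lies in the subalgebra generated by the earlier cells. Thus, in each colour, $B$ is the direct sum of the graded objects
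$$\Phi_m(O(m)),\qquad\text{where}\quad\Phi_m(M)=\Big(M\otimes\bigotimes_\alpha V_\alpha^{\otimes m_\alpha}\Big)_{\Sg_m}.$$
Here $m=(m_\alpha)$ runs over the finitely supported families of natural numbers, $\Sg_m=\prod\Sg_{m_\alpha}$, and $O(m)$ is the component of $O$ with $m_\alpha$ inputs of the colour of $V_\alpha$ for each $\alpha$.

Put $m<m'$ if $m_\alpha<m'_\alpha$ at the largest $\alpha$ where the two families differ. This is a well-ordering. The differential of $B$ is the sum of the differential of $O$, which preserves $m$, and of a term which strictly lowers $m$. We obtain a continuous well-ordered filtration of $B$ by subcomplexes, with quotients the complexes $\Phi_m(O(m))$. The algebra $\phi_!B$ has the same cells, and a corresponding filtration with quotients $\Phi_m(O'(m))$. By (\ref{young}), $\Phi_m$ is, up to a shift, the degreewise extension of an exact functor. Hence $\Phi_m(O(m))\to\Phi_m(O'(m))$ is a quasi-isomorphism. Since filtered colimits are exact, transfinite induction completes the proof.\end{proof}

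Applied to a cofibrant replacement in (\ref{operads}), the theorem shows that homotopy $O$-algebras in the sense of \cite{BM} can be rectified to $O$-algebras, for every operad $O$. We write $\cdga(\cA)$ for the $\infty$-category obtained from cdgas by inverting quasi-isomorphisms.

\begin{thm}\label{infty}The functor $\cdga(\cA)\to\CAlg(\cD(\cA))$ is an equivalence.\end{thm}

\begin{proof}We follow Lurie's method of comparing monads. Both sides have conservative forgetful functors to $\cD(\cA)$, and these have left adjoints. The forgetful functor of $\CAlg(\cD(\cA))$ preserves geometric realizations. By \cite[cor. 4.7.3.16]{L}, it remains to check that free algebras agree, and that the forgetful functor of $\cdga(\cA)$ preserves geometric realizations too.

Let $V$ be a cellular complex. The ordering used in (\ref{rectify}) gives a degreewise split equivariant filtration of $V^{\otimes r}$, whose quotients are induced from the $\Sg_m$-objects $\bigotimes V_\alpha^{\otimes m_\alpha}$. By (\ref{young}), $(V^{\otimes r})_{h\Sg_r}\to\Sym^rV$ is a quasi-isomorphism. So free algebras agree.

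A simplicial object of $\cdga(\cA)$ is represented by a simplicial cdga $B_\bullet$ which is cellular for the projective model structure on diagrams, and its realization is represented by $\mathrm{colim}\,B_\bullet$, cf. \cite[1.3.4]{L}. We have to show that the direct sum total complex of $B_\bullet$ maps quasi-isomorphically to $\mathrm{colim}\,B_\bullet$. The cells of $B_\bullet$ have the form $k[\Delta[d_\alpha]]\otimes_kV_\alpha$, and $\mathrm{colim}\,B_\bullet$ is a cellular cdga with cells $V_\alpha$. Filter both as in (\ref{rectify}). On the $m$-th quotient, our map is obtained by applying $\Phi_m$ to the augmentation
$$C_*\Big(\prod_\alpha\Delta[d_\alpha]^{m_\alpha};k\Big)\to k.$$
The augmentation is a quasi-isomorphism, and $\Phi_m$ preserves these.\end{proof}

\begin{cor}\label{cochains}Define polynomial forms by means of a $\Sg$-flat object $P$. Then the cdga $A(X)$ is naturally equivalent to the $E_\infty$-algebra of cochains $I^X$.\end{cor}

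\begin{proof}By (\ref{poincare}), $\Omega_\bullet$ is a Reedy fibrant replacement of the constant simplicial cdga $I$. Hence $A(X)$ is the homotopy limit of the constant diagram $I$ over $X$, cf. \cite[ch. 5]{Hov}. Now apply (\ref{infty}).\end{proof}

\section{The Verlinde categories}

From now on, $k$ is algebraically closed of characteristic $p>0$. We show that de Rham bases exist over $k$.

\begin{tit}\emph{Review of $\Ver_{p^n}$.}\label{ver}\end{tit}

Let $G=SL_2$. We write $L(i)$ resp. $T(i)$ for the simple resp. indecomposable tilting module of highest weight $i$, and $(-)^{(j)}$ for the $j$-th Frobenius twist. The Steinberg modules are $\St_j=L(p^j-1)=T(p^j-1)$. Tilting modules are closed under tensor products.

We use the following results of \cite[thm. 1.3, prp. 3.5 and sect. 4]{BEO}, cf. also \cite{C}. There is a chain of tensor categories $\Ver_p\subset\Ver_{p^2}\subset\cdots$, each of which is \emph{finite}, i.e. has enough projectives and finitely many simple objects. For each $n$ there is a $k$-linear strong symmetric monoidal functor $F$ from tilting modules to $\Ver_{p^n}$ such that\vspace{1ex}

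(i) $F$ kills $T(i)$ for $i\geq p^n-1$, and is fully faithful on sums of the $T(i)$ with $i<p^n-1$;

(ii) the indecomposable projectives are the $FT(i)$ with $p^{n-1}-1\leq i\leq p^n-2$;

(iii) the Frobenius-Perron dimension of $FT$ is the value of the character of $T$ at $\exp(\pi\sqrt{-1}/p^n)$.\vspace{1ex}

\noindent The union of the chain is $\Ver_{p^\infty}$, and we denote its completion by $\cV$.

\begin{thm}\label{threshold}Let $P$ be a non-zero projective object of $\Ver_{p^n}$. Then $P^{\otimes r}$ is $\Sg_r$-flat if and only if $r<p^n$.\end{thm}

The proof is given in (\ref{proof1}). For $r=p$, the statement expresses that the Frobenius functor of $\Ver_{p^n}$ kills projectives if $n\geq2$; this case is known, cf. Etingof-Ostrik \cite{EO}.

\begin{thm}\label{main}(a) The base $\cV$ is a de Rham base. Thus every operad in $\Ch(\cV)$ is admissible, every weak equivalence of operads induces a Quillen equivalence, and $\cdga(\cV)\simeq\CAlg(\cD(\cV))$.

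(b) If a tensor category $\cC$ admits a tensor functor to $\Ver_{p^n}$ for some finite $n$, then $\widehat{\cC}$ satisfies none of the conditions of (\ref{criterion}).\end{thm}

\begin{proof}(a) Choose inductively epimorphisms $I\leftarrow P_1\leftarrow P_2\leftarrow\cdots$, with $P_n$ projective in $\Ver_{p^n}$. They define a pro-object $P$ with an epimorphism $P\to I$. The pro-object $P^{\otimes r}$ is given by the $P_n^{\otimes r}$, which are $\Sg_r$-flat as soon as $p^n>r$, by (\ref{threshold}). Finite limits and colimits of such towers are computed levelwise, so $P$ is $\Sg$-flat. This is (\ref{criterion}a). The remaining assertions are (\ref{criterion}f), (\ref{rectify}) and (\ref{infty}).

(b) The tensor functor extends to an exact strong symmetric monoidal functor between completions, where the cardinal for $\Ver_{p^n}$ is chosen large enough. Such a functor preserves commutative intervals. So if $\widehat{\cC}$ were a de Rham base, the completion of $\Ver_{p^n}$ would be one too. By (\ref{hat}) and (\ref{criterion}d), the projectives of $\Ver_{p^n}$ would then be $\Sg$-flat, contrary to (\ref{threshold}).\end{proof}

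\begin{rmk}Part (b) applies to all Frobenius exact tensor categories of moderate growth \cite{CEO}, in particular to representations of affine group schemes and supergroup schemes. By the recent preprints \cite{O}, \cite{CF2}, it also applies to all finite tensor categories. It is conjectured that every tensor category of moderate growth maps to $\Ver_{p^\infty}$ \cite[conj. 1.4]{BEO}. Granting this, any example of moderate growth has to involve Verlinde categories of unbounded level.\end{rmk}

\begin{exm}The first step of the Poincar\'e lemma can be seen by hand for $p=2$. The category $\Ver_4$ contains Venkatesh's category \cite{V} of vector spaces with an operator $\partial$ of square zero. The operator acts on tensor products by the Leibniz rule, and the symmetry is
$$a\otimes b\mapsto b\otimes a+\partial b\otimes\partial a.$$
The projective cover of the unit has a basis $t,\partial t$. For ordinary polynomial forms in characteristic $2$, the Poincar\'e lemma fails because $t^2$ is closed. Here
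$$d(t^2)=dt\cdot t+t\cdot dt=\partial t\cdot d(\partial t)\neq0.$$
By (\ref{threshold}), this category repairs the Poincar\'e lemma in polynomial degrees below $4$, and $\Ver_{2^n}$ repairs it in degrees below $2^n$.\end{exm}

\section{$p$-adic homotopy theory}

In this section $k=\overline{\FF}_p$, and $A(X)$ is the cdga of polynomial forms in $\cV$ defined by the object $P$ of (\ref{main}). Extension of scalars $-\otimes_kI:\cD(k)\to\cD(\cV)$ has a lax symmetric monoidal right adjoint. It sends $I$ to the $E_\infty$-algebra $R=\RHom(I,I)$ over $k$, whose cohomology is $\Ext^*_{\cV}(I,I)$. Thus $H^0(R)=k$, and $H^d(R)=0$ for $d<0$.

\begin{tit}\emph{Steenrod operations and Mandell's theorem.}\label{steenrod}\end{tit}

The cohomology of an $E_\infty$-algebra over $k$ carries natural operations $\PP^s$, $s\in\ZZ$, cf. May \cite{May}. They have degree $2s(p-1)$ for odd $p$; for $p=2$ we write $\PP^s$ for $Sq^s$. They are additive and Frobenius-semilinear, commute with suspension, and satisfy the Cartan formula. On a class $a$, the operation $\PP^s$ is the $p$-th power if $2s=|a|$ (resp. $s=|a|$ for $p=2$), and it vanishes for larger $s$. In general $\PP^0$ is not the identity, and the operations with $s<0$ need not vanish.

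Let $X$ be a connected $p$-complete nilpotent space of finite $p$-type, the last condition meaning that each $H_i(X;\FF_p)$ is finite. We need three facts from Mandell's proof of his main theorem \cite{Man}.\vspace{1ex}

(i) The evaluation map $X\to\Map(k^X,k)$ is a weak equivalence, where $\Map$ is the space of maps of $E_\infty$-algebras over $k$.

(ii) For $m\geq1$, the algebra $k^{K(\ZZ/p,m)}$ is obtained from the free $E_\infty$-algebra on a class $a$ of degree $m$ by attaching one cell along $a-\PP^0a$ \cite[thm. 6.2]{Man}.

(iii) The algebra $k^X$ lies in the closure of the $k^{K(\ZZ/p,m)}$ under colimits. This comes from the Eilenberg-Moore theorem, applied to a principal refinement of the Postnikov tower, and from $k^{K(\ZZ_p,m)}\simeq\mathrm{colim}_j\,k^{K(\ZZ/p^j,m)}$.

\begin{prp}\label{nilpotent}Every class of positive degree in $H^*(R)$ is killed by a power of $\PP^0$.\end{prp}

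The proof is given in (\ref{proof2}).

\begin{thm}\label{padic}Let $X$ be a connected $p$-complete nilpotent space of finite $p$-type, and let $Y$ be any space. Then polynomial forms induce a weak equivalence
$$\Map(Y,X)\longrightarrow\Map_{\cdga(\cV)}(A(X),A(Y)).$$
In particular, $X$ is recovered from the strictly commutative algebra $A(X)$ as the derived space of maps $A(X)\to I$.\end{thm}

\begin{proof}By (\ref{infty}) and (\ref{cochains}), we may replace $A(X)$ by $k^X\otimes_kI$ and $A(Y)$ by $I^Y$. By adjunction, the map in question is then obtained by applying $\Map(Y,-)$ to
$$X\to\Map(k^X,k)\to\Map(k^X,R).$$
The first arrow is a weak equivalence by (\ref{steenrod}i). The algebras $C$ for which $\Map(C,k)\to\Map(C,R)$ is a weak equivalence are closed under colimits. So by (\ref{steenrod}iii), it suffices to treat $C_m=k^{K(\ZZ/p,m)}$.

For any $E_\infty$-algebra $B$ over $k$, the space $\Map(C_m,B)$ is pointed by the augmentation of $C_m$. By (\ref{steenrod}ii), there is for $i\geq1$ a natural exact sequence
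$$H^{m-i-1}B\xrightarrow{1-\PP^0}H^{m-i-1}B\to\pi_i\Map(C_m,B)\to H^{m-i}B\xrightarrow{1-\PP^0}H^{m-i}B.$$
The map $k\to R$ is an isomorphism on cohomology in degrees $\leq0$. In positive degrees, $1-\PP^0$ is bijective on $H^*(R)$ by (\ref{nilpotent}). Hence $\Map(C_m,k)\to\Map(C_m,R)$ induces a weak equivalence on based loop spaces, for every $m$. This suffices, because $C_m\simeq k\otimes_{C_{m+1}}k$ by the Eilenberg-Moore theorem, so that $\Map(C_m,B)\simeq\Omega\Map(C_{m+1},B)$.\end{proof}

\section{Appendix}

We prove (\ref{threshold}) and (\ref{nilpotent}), with the notation of (\ref{ver}). Fix $n$, and put
$$Q=\bigoplus_{i=p^{n-1}-1}^{p^n-2}T(i),\qquad\omega=\Hom(FQ,-),\qquad K=\St_1^{(n-1)}.$$
By (\ref{ver}ii), $\omega$ is an exact faithful functor from $\Ver_{p^n}$ to vector spaces. By (\ref{ver}i), $\omega(FT)=\Hom_G(Q,T)$ for every tilting module $T$ with weights $<p^n-1$. The following lemma is close to the description of $\Ver_{p^n}$ as a Serre quotient given by Newton \cite{N}.

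\begin{lma}\label{sl2}Let $n\geq2$. The functor $\Hom_G(Q,-)$ is exact on finite dimensional $G$-modules with weights $<p^n$. For $\lambda<p^n$, it kills $L(\lambda)$ iff $\lambda\geq(p-1)p^{n-1}$, and in this case $L(\lambda)\cong L(\lambda_0)\otimes K$ for some $\lambda_0$.\end{lma}

\begin{proof}Put $h=p^{n-1}$. The highest weights of the summands of $Q$ are the numbers $i=2h-2-\mu+hb$ with $0\leq\mu<h$ and $0\leq b\leq p-2$. By Donkin's formula, $T(i)=T(2h-2-\mu)\otimes L(b)^{(n-1)}$, and the first factor restricts to the projective cover of $L(\mu)$ over the Frobenius kernel $G_{n-1}$, cf. \cite[II.E.9]{J}.

Write $\lambda=\lambda_0+h\lambda_1$ with $0\leq\lambda_0<h$ and $0\leq\lambda_1<p$. Then $L(\lambda)=L(\lambda_0)\otimes L(\lambda_1)^{(n-1)}$ by Steinberg's theorem. The Hochschild-Serre spectral sequence for $G_{n-1}$ shows that $\Ext^*_G(T(i),L(\lambda))$ is zero if $\lambda_0\neq\mu$, and is $\Ext^*_G(L(b),L(\lambda_1))$ if $\lambda_0=\mu$. The simple modules $L(b)$ and $L(\lambda_1)$ are tilting, so the higher Ext-groups vanish. This proves exactness. A non-zero map from some $T(i)$ to $L(\lambda)$ exists iff $\lambda_1\leq p-2$.\end{proof}

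\begin{tit}\emph{Proof of Theorem (\ref{threshold}).}\label{proof1}\end{tit}

We study tensor powers indexed by elementary abelian groups, as Coulembier and Flake do in their approach to higher Frobenius functors \cite{CF}. Two simple observations will be used. First, an object with an action of a $p$-group has a finite filtration with trivial action on the quotients, since the augmentation ideal is nilpotent. Secondly, if $P$ is projective and $X\neq0$, then $P$ is a summand of $P\otimes X^*\otimes X$. Hence $P^{\otimes r}$ is an equivariant summand of $(P\otimes X^*)^{\otimes r}\otimes X^{\otimes r}$.\vspace{1ex}

\noindent\emph{Flatness for $r<p^n$.} For $n=1$ the order of $\Sg_r$ is prime to $p$, so let $n\geq2$. For a non-trivial elementary abelian $p$-group $E$, let $e\in H^*(E;k)$ be the product of the Bocksteins $\beta\chi$ of all non-zero homomorphisms $\chi:E\to\FF_p$. The class $e$ restricts to zero on every proper subgroup.

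Call an $E$-object $N$ of $\Ver_{p^n}$ \emph{torsion} if each $H^i(E;N)$ is killed by a power of $e$. Equivalently, $H^*(E;\omega N)[e^{-1}]=0$. Torsion objects are closed under summands and extensions. They are closed under tensoring with an object $X$ with trivial action, since $H^i(E;N\otimes X)=H^i(E;N)\otimes X$. By the first observation, they are closed under tensoring with any $E$-object.

Let $E$ have order $p^j$ with $1\leq j<n$, and let it act on itself by translation. We claim that $P^{\otimes E}$ is torsion. For a finite dimensional vector space $W$, the map $w\mapsto w^{\otimes E}$ induces a natural isomorphism
\begin{equation}\label{tate}W^{(j)}\otimes H^*(E;k)[e^{-1}]\cong H^*(E;W^{\otimes E})[e^{-1}].\end{equation}
Indeed, this map is additive modulo transfers from proper subgroups, which are killed by $e$. A basis of $W$ makes $W^{\otimes E}$ a permutation module. Its fixed basis vectors are the $w^{\otimes E}$, and the cohomology of the other orbits is killed by $e$.

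Take $W=\St_{n-j}$. Then $W^{\otimes E}$ is a tilting module of highest weight $p^n-p^j<p^n-1$, and (\ref{tate}) is an isomorphism of $G$-modules by naturality. By (\ref{sl2}),
$$H^*(E;\omega(FW^{\otimes E}))[e^{-1}]\cong\Hom_G(Q,W^{(j)})\otimes H^*(E;k)[e^{-1}].$$
This vanishes, again by (\ref{sl2}), since $W^{(j)}=L(p^n-p^j)$ and $p^n-p^j\geq(p-1)p^{n-1}$. So $(FW)^{\otimes E}$ is torsion. As $FW\neq0$, the claim follows from the second observation.

Now let $E$ be any non-trivial elementary abelian $p$-subgroup of $\Sg_r$. It has an orbit isomorphic to a quotient group $\bar{E}$ of order $p^j$, with $1\leq j<n$ because $r<p^n$. The object $P^{\otimes\bar{E}}$ is torsion over $\bar{E}$. It is then torsion over $E$ by the K\"unneth formula, since $\bar{E}$ is a direct factor of $E$ and its class $e$ divides that of $E$. Tensoring with the factors indexed by the other orbits, we see that $P^{\otimes r}$ is torsion over $E$.

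We deduce, by induction on the order of $E$, that $M=\omega(P^{\otimes r})$ is a free $kE$-module. Up to a scalar, $\beta\chi$ is the class of the exact sequence
$$0\to k\to k[E/\ker\chi]\to k[E/\ker\chi]\to k\to0.$$
By induction $M$ is free over $\ker\chi$, so the middle terms become free after tensoring with $M$. Hence each $\beta\chi$, and therefore $e$, acts injectively on $H^{>0}(E;M)$. As $P^{\otimes r}$ is torsion, $H^1(E;M)=0$, and $M$ is free.

By Chouinard's theorem \cite{Ch}, a module over a finite group is projective if it is projective over all elementary abelian $p$-subgroups. So $M$ is a projective $k\Sg_r$-module, and $P^{\otimes r}$ is $\Sg_r$-flat.\vspace{1ex}

\noindent\emph{Failure for $r\geq p^n$.} Let $\Gamma$ be a Sylow $p$-subgroup of $\Sg_{p^n}\subset\Sg_r$, and suppose that $P^{\otimes r}$ is $\Gamma$-flat. By the first observation, $\Gamma$-flat objects are closed under tensoring with any $\Gamma$-object. By the second, $X^{\otimes r}$ is $\Gamma$-flat for the projective object $X=F\St_{n-1}$. Since tensoring with $X$ is exact and faithful, $N=X^{\otimes p^n}$ is $\Gamma$-flat as well.

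A composition series of $k\Gamma$ now gives a filtration of $N=(k\Gamma\otimes_kN)_\Gamma$ with $|\Gamma|$ quotients, all isomorphic to $N_\Gamma$. The Frobenius-Perron dimension is additive and multiplicative, and its values are algebraic integers. So if $\delta$ is the dimension of $X$, then $\delta^{p^n}/|\Gamma|$ is an algebraic integer. By (\ref{ver}iii), $\delta$ is a root of unity times $(1-\zeta^{p^{n-1}})/(1-\zeta)$, where $\zeta$ is a primitive $p^n$-th root of unity. For a valuation with $v(p)=1$, we get
$$v(\delta^{p^n})=p^n\Big(\frac{1}{p-1}-\frac{1}{p^{n-1}(p-1)}\Big)=\frac{p^n-p}{p-1}<\frac{p^n-1}{p-1}=v(|\Gamma|).$$
This is a contradiction.\qed

\begin{tit}\emph{Proof of Proposition (\ref{nilpotent}).}\label{proof2}\end{tit}

By (\ref{hat}), a class in $H^d(R)$, $d>0$, is represented by a Yoneda extension in $\Ver_{p^\infty}$. It therefore comes from a class $\zeta\in\Ext^d_{\Ver_{p^n}}(I,I)$ for some $n\geq2$. We shall lift it to an $E_\infty$-algebra $R'$ in which the Steenrod operations can be computed.\vspace{1ex}

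\noindent(i) \emph{The algebra $R'$.} Let $\cD_G$ be the ind-completion of the bounded derived $\infty$-category $\cD^b(\Rep\,G)$ of finite dimensional $G$-modules. Tilting modules generate $\cD^b(\Rep\,G)$ and have no higher extensions among themselves. So this category is equivalent, as a symmetric monoidal $\infty$-category, to that of bounded complexes of tilting modules. Thus $F$ extends to an exact $k$-linear symmetric monoidal functor $\cD^b(\Rep\,G)\to\cD^b(\Ver_{p^n})$, and further to a colimit-preserving one $F:\cD_G\to\cD(\cV)$.

We have $\St_{n-1}\otimes K=\St_n$, with $F\St_n=0$ and $F\St_{n-1}\neq0$. Hence $FK=0$. Let $k\to\II$ be the finite localization of the unit of $\cD_G$ away from the self-dual compact object $K$, cf. \cite[3.3]{HPS}. It is characterized by two properties: $\II\otimes K=0$, and the fibre of $k\to\II$ lies in the localizing tensor ideal generated by $K$. The object $\II$ is idempotent, hence an $E_\infty$-algebra \cite[4.8.2]{L}, and $F\II\simeq I$. So $F$ induces a map of $E_\infty$-algebras over $k$
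$$\rho:R'=\RHom_G(k,\II)\to R.$$

\noindent(ii) \emph{The class $\zeta$ lifts to $R'$.} Represent $\zeta$ by a cocycle on a projective resolution of $I$ in $\Ver_{p^n}$. By (\ref{ver}), the resolution is the image of an augmented complex of tilting modules $\cdots\to T_1\to T_0\to k$ with weights $<p^n-1$, and the cocycle is the image of a cocycle $c:T_d\to k$. Let $Z$ be the complex
$$T_d/\mathrm{im}\,T_{d+1}\to T_{d-1}\to\cdots\to T_0,$$
with its maps $\epsilon:Z\to k$ and $c:Z\to k[d]$.

The functor $\Hom_G(Q,-)$ makes the augmented complex exact. By (\ref{sl2}), all composition factors of the cohomology of the cone of $\epsilon$ are of the form $L(\lambda_0)\otimes K$. Hence $\II\otimes\epsilon$ and $F\epsilon$ are invertible, and $(\II\otimes c)(\II\otimes\epsilon)^{-1}$ is a class in $H^d(R')$. Its image under $\rho$ comes from $(Fc)(F\epsilon)^{-1}\in\Ext^d_{\Ver_{p^n}}(I,I)$. The latter class is $\zeta$: both restrict to the class of $Fc$ on the truncated resolution $FT_{d+1}\to\cdots\to FT_0$, and this restriction is injective.\vspace{1ex}

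\noindent(iii) \emph{The cohomology of $R'$.} Let $B\subset G$ be a Borel subgroup, with unipotent radical $U=\mathrm{Spec}\,k[u]$. We measure weights for the maximal torus so that $u$ has weight $1$, and write $\chi$ for the corresponding character of $B$. By \cite[I.4.27]{J},
$$H^*(U;k)=k[y_1,y_2,\dots]\otimes\Lambda(z_0,z_1,\dots).$$
For odd $p$, the classes $y_i$ and $z_i$ have degree $2$ resp. $1$, and both have weight $p^i$. For $p=2$, the $z_i$ are to be omitted, and $y_i$ has degree $1$ and weight $2^{i-1}$. Pullback along Frobenius raises all indices by one. Put $x_i=y_i$ for odd $p$, and $x_i=y_i^2$ for $p=2$. Then $x_i$ spans the part of $H^2(U;k)$ of weight $p^i$. We view it as a map $k\to\chi^{-p^i}[2]$ in the category $\cD_B$, defined like $\cD_G$.

As a $U$-module, $\St_1$ is the space of polynomials in $u$ of degree $<p$, and it is free over the Frobenius kernel $U_1$. Differentiation gives an exact sequence
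$$0\to k\to\St_1\to\St_1\to k\to0,$$
which is $B$-equivariant after twisting its terms by characters. Its class restricts to a generator of $H^2(U_1;k)$, so it has weight $p$ and is a non-zero multiple of $x_1$. Hence the cone of $x_1$ lies in the thick tensor ideal generated by $\St_1$.

Next, $\Ext^*_U(\St_1,\St_1)=H^*(U/U_1;\End_{U_1}\St_1)$. In degree $2m$, the weights of this group are at least $mp^2-C$, for a constant $C$. Since $x_1^m$ has weight $mp$, it acts as zero on $\St_1$ for large $m$.

We pull these two facts back along the $(n-1)$-st power of Frobenius. They say that the cone of $x_n$ lies in the tensor ideal generated by $K$, and that $x_n$ acts nilpotently on $K$. Thus the telescope of $x_n$ has the two properties which characterize the restriction of $\II$ to $B$. Restriction $\cD_G\to\cD_B$ is fully faithful \cite[II.4.7]{J}, so $R'=\RHom_B(k,\II)$.

Let $S$ be the commutative algebra $\bigoplus_{w\in\ZZ}\chi^w$. The $E_\infty$-algebra $\RHom_B(k,S)$ has cohomology $H^*(U;k)$. Both it and $R'$ map to the $E_\infty$-algebra $\RHom_B(k,S\otimes\II)$, whose cohomology is
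$$H=H^*(U;k)[y_n^{-1}].$$
This identifies $H^*(R')$ with the weight zero part $H_0$ of $H$, compatibly with Steenrod operations.\vspace{1ex}

\noindent(iv) \emph{Nilpotence.} By the Cartan formula, the total operation $\PP=\sum_s\PP^s\tau^s$ is a ring homomorphism $H\to H((\tau^{-1}))$. Each $\PP^s$ multiplies weights by $p$, since it is semilinear and commutes with the automorphisms of $S$ given by the torus. Degrees and weights then leave only the possibility
$$\PP(y_i)=c_i\,y_{i+1}+y_i^p\,\tau,\qquad\PP(z_i)=c_i'\,z_{i+1},$$
for scalars $c_i,c_i'$. In particular, the ideal $\mathfrak{a}\subset H$ generated by the $y_i$ with $i>n$ and the $z_i$ with $i\geq n$ is stable under all $\PP^s$.

The weight zero part of $\mathfrak{a}$ is generated, as an ideal of $H_0$, by the elements $y_iy_n^{-p^{i-n}}$ $(i>n)$ and $z_iy_n^{-p^{i-n}}$ $(i\geq n)$. These have negative degree, so $\rho$ kills them. It therefore suffices to show that $\PP^0$ is nilpotent in each positive degree of
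$$(H/\mathfrak{a})_0=\big(k[y_1,\dots,y_{n-1},y_n^{\pm1}]\otimes\Lambda(z_0,\dots,z_{n-1})\big)_0.$$
In $H/\mathfrak{a}$ we have $\PP(y_n^{\pm1})=(y_n^p\tau)^{\pm1}$. A monomial of weight zero is determined by its exponents $a_i$ of $y_i$ and $b_i$ of $z_i$ for $i<n$. Its degree is
$$\sum_{i<n}a_i\,|y_i|\,(1-p^{i-n})+\sum_{i<n}b_i\,(1-2p^{i-n}).$$
All coefficients in this sum are positive, so there are finitely many such monomials of degree $d$.

The operation $\PP^0$ raises the index of every $z_i$ occurring in a monomial, and creates no new exterior factors. So after $n$ applications, only monomials in the $y_i$ are left. For such a monomial of degree $d>0$, let $i<n$ be the least index with $a_i\neq0$, and let $p^v$ be the exact power of $p$ dividing $a_i$. Then
$$\PP(y_i^{a_i})=\big(c_i^{p^v}y_{i+1}^{p^v}+y_i^{p^{v+1}}\tau^{p^v}\big)^{a_i/p^v},$$
while the images of the other factors only involve variables of index $>i$. Hence $\PP^0$ sends our monomial to a linear combination of monomials for which the pair $(i,v)$ is lexicographically larger. Only finitely many pairs occur in degree $d$, so $\PP^0$ is nilpotent there.\qed

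\begin{rmk}The ring $(H/\mathfrak{a})_0$ is the one which Benson and Etingof conjecture to be $\Ext^*_{\Ver_{p^n}}(I,I)$, and they discuss possible actions of Steenrod operations on it \cite{BE}. The proof above does not depend on their conjecture.\end{rmk}

\end{document}
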